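# A Dichotomy for Truthful Combinatorial Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract**

Some classes of submodular valuations admit efficient truthful-in-expectation auctions with a constant approximation ratio. Dobzinski and Vondrák constructed succinctly represented classes that do not. We determine where the boundary between polylogarithmic and polynomial ratios lies.

Consider any succinctly represented class of submodular valuations that is closed under sums and under making copies of items. With $n$ bidders and $m$ items, either the class has an efficient approximately truthful-in-expectation mechanism with ratio $O(\log nm)$, or no such mechanism achieves ratio $(nm)^\gamma$, for some $\gamma>0$, unless $NP=RP$. The first case holds when an explicit entropy-like extension of every valuation in the class is concave, and the second holds otherwise.

The same criterion classifies every bidding language generated by finitely many monotone functions, with or without complementarities. Here the positive side is an exactly truthful-in-expectation mechanism with a polylogarithmic ratio. As consequences, sums of budget-additive valuations are polynomially hard already with budget 2 and item values 1 and 2. Moreover, if an item may play several roles in one term of a bid, then coverage is the only language that is not polynomially hard.

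## 1 Introduction

For which valuations can an auction be truthful, computationally efficient, and close to optimal? Research on this question has produced mechanisms for some classes and impossibility results for others. It has not produced a way to tell, given a class, which of the two to expect. This paper gives such a criterion.

A combinatorial auction allocates disjoint subsets $S_1,\dots,S_n$ of a set $M$ of $m$ items to $n\ge2$ bidders. Bidder $i$ has a monotone valuation $v_i:2^M\to\mathbb Q_+$ with $v_i(\emptyset)=0$. A mechanism has *ratio* $\alpha\ge1$ if its expected welfare $\mathbf E\sum_i v_i(S_i)$ is at least $1/\alpha$ of the optimum. It is *efficient* if it runs in expected polynomial time. It is *truthful in expectation* if, whatever the others report, the true report maximizes a bidder's expected value minus payment. It is *$(1-\epsilon)$-truthful in expectation* if payments are nonnegative and the true report earns at least $1-\epsilon$ times the expected utility of any report.

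Without incentives, submodular valuations admit ratio $e/(e-1)$ [19]. Dughmi, Roughgarden and Yan [11] matched this ratio truthfully in expectation for coverage valuations and, given a suitable oracle, for sums of gross substitutes. Their method, convex rounding, needs a certain extension of the valuation to be concave. They noted that this concavity fails for a small budget-additive function. For valuations with complements, Abraham, Babaioff, Dughmi and Roughgarden [1] used a different method to obtain ratio $O(\log^k m)$ for hypergraph valuations of rank $k$.

On the negative side, Dobzinski [6] and Dughmi and Vondrák [12] proved polynomial lower bounds for submodular valuations given by value oracles. Dobzinski and Vondrák [8] obtained the first computational versions. For each constant $n$, they used list-decodable codes to build a succinct submodular class on which truthfulness in expectation cannot achieve ratio $n^\gamma$, unless $NP\subseteq P/poly$. They asked for impossibility results for specific bidding languages. Other computational lower bounds for natural languages concern VCG-based mechanisms [4, 5]. With demand queries the situation is different: there is a constant-factor separation [3], and the truthful ratio for XOS bidders has been brought down to $O(\log\log m)$ [2, 18].

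**Languages and the criterion** Let $f$ be a valuation on $[k]$, whose elements we call *roles*. A *term of type $f$* is given by pairwise disjoint lists $A_1,\dots,A_k\subseteq M$, and is the function
$$S\mapsto f(\{a: S\cap A_a\neq\emptyset\}).$$
Thus the items of $A_a$ are interchangeable copies that can fill role $a$. A *bid* in the language $\mathcal L(\Gamma)$ is an explicit nonnegative rational combination of terms with types in $\Gamma$. Coverage is the case $k=1$. Hypergraph valuations use conjunctions, with lists of size one.

A class $\mathcal C$ is *succinctly represented* if values can be computed in polynomial time from an encoding of the valuation. It is *closed* if, for each $f\in\mathcal C$, the bids of $\mathcal L(f)$ belong to $\mathcal C$ and can be converted to its encoding in polynomial time.

By Möbius inversion, every $f$ has a unique expansion
$$f(T)=\sum_{\emptyset\ne W\subseteq[k]}c_W\,\mathbf 1[T\cap W\neq\emptyset].$$
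Coverage functions are those with all $c_W\ge0$. Write $x(W)=\sum_{a\in W}x_a$. We call $f$ **entropy-concave** if $-\sum_W c_W\,x(W)\ln x(W)$ is concave on $(0,\infty)^k$. Equivalently,
$$Q_f(x,d):=\sum_W c_W\frac{d(W)^2}{x(W)}\ \ge\ 0\qquad\text{for all }x\in(0,\infty)^k,\ d\in\mathbb R^k.$$
For a given $f$ this is a first-order statement about the reals, so it is decidable.

**Our main results** The first theorem is in the model of [8].

**Theorem 1.1.** *Let $\mathcal C$ be a closed, succinctly represented class of submodular valuations.*

1. *If every valuation in $\mathcal C$ is entropy-concave, then for every $\epsilon>0$ there is an efficient $(1-\epsilon)$-truthful-in-expectation mechanism with ratio $O(\log nm)$. If multilinear extensions can be computed in polynomial time, it can be made exactly truthful in expectation.*
2. *Otherwise there are $\epsilon,\gamma>0$ such that no efficient truthful-in-expectation or $(1-\epsilon)$-truthful-in-expectation mechanism has ratio $(nm)^\gamma$, unless $NP=RP$.*

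The second theorem does not assume submodularity.

**Theorem 1.2.** *Let $\Gamma$ be a finite set of valuations, each on at most $k$ roles. Without incentives, $\mathcal L(\Gamma)$ always has an efficient algorithm with ratio $O(\log^k nm)$.*

1. *If every $f\in\Gamma$ is entropy-concave, there is an efficient truthful-in-expectation mechanism with ratio $O(\log^k nm)$.*
2. *Otherwise the conclusion of Theorem 1.1(2) holds for $\mathcal L(\Gamma)$.*

The lower bounds also hold for Bayesian incentive compatibility with i.i.d. bidders. This is consistent with the Bayesian black-box reductions [9], whose running time depends on the size of the type space; see [13] for lower bounds on such reductions.

**Results for specific languages** Section 4 derives the following.

- Sums of budget-additive functions $\min\{2,\,|S\cap A|+2|S\cap B|\}$ are polynomially hard.
- For every $\mu>0$, there is a polynomially hard submodular language whose bids are all within a factor $1+\mu$ of coverage bids.
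- If the lists of a term may overlap, every finite language either consists of coverage functions, and has ratio $e/(e-1)$, or is polynomially hard.
- Gross substitutes and supermodular types are entropy-concave. A single mechanism therefore handles bids that mix the substitutes of [11] with the complements of [1].

**A word on our techniques** The *Poisson extension* $F(x)$ of $f$ is the expected value of a set that contains each $a$ independently with probability $1-e^{-x_a}$. Thus $F(x)=\sum_Wc_W(1-e^{-x(W)})$, and for every $t_0\ge0$,
$$\int_{t_0}^\infty d^{\top}\nabla^2F(tx)\,d\;dt=-\sum_W c_W\,e^{-t_0x(W)}\,\frac{d(W)^2}{x(W)}.\tag{1}$$
The mechanism of [11] needs $F$ to be concave at every point. By (1), entropy-concavity says that $F$ is concave on average along every ray. Both halves of the dichotomy come from this identity.

The mechanism uses convex rounding [11], but first multiplies each bidder's fractional bundle by a random factor with density $t^{-2}$. This averages the Hessian along a ray. To keep the allocation feasible we discard items at random, as in [1, 7], and correlate the factors of different bidders.

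The lower bound follows the plan of [12, 8]. It starts from a random instance of the kind used in [6] and repeatedly doubles the set that one bidder cares about. The new ingredient is that a single violation of the criterion lets the language express a *homogeneous* function that is not concave. Homogeneity turns any constant hardness gap into a constant-factor gain at every doubling, whatever lotteries the mechanism uses. The gap of Max-Cut then suffices, and neither codes nor advice are needed.

**Open questions** We do not determine which entropy-concave languages admit a constant ratio, or the best exponent $\gamma$ for the others. Single budget-additive functions, and XOS functions given by a list of clauses, do not form closed classes, so our theorems do not cover them.

## 2 Hardness when Entropy-Concavity Fails

We prove a statement that is more general in two respects.

First, terms may count items. A *counting type* is a monotone function $f:\mathbb N^k\to\mathbb Q_+$ with $f(0)=0$ that depends only on the numbers $\min\{n_a,q\}$, for some constant $q$. Its terms are $S\mapsto f(|S\cap A_1|,\dots,|S\cap A_k|)$ with disjoint lists. Its Poisson extension $F(y)$ is the expectation of $f$ at independent Poisson variables with means $y_1,\dots,y_k$. The types of Section 1 are the case $q=1$.

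Second, the mechanism may be Bayesian. It receives a polynomial-size sampler for a finitely supported prior, and the bidders' valuations are drawn independently from this prior. Its ratio compares expected welfare with the expected optimum. It is *$(1-\epsilon)$-Bayesian incentive compatible* if payments are nonnegative and the $(1-\epsilon)$ inequality holds in expectation over the other bidders, for true and reported valuations in the support.

This includes $(1-\epsilon)$-truthfulness in expectation. It also includes exact incentive compatibility with arbitrary payments. Indeed, shift each bidder's expected payments so that their minimum over the support is zero; truthful utilities are then nonnegative. Our reduction never computes payments.

**Theorem 2.1.** *Let $f$ be a counting type such that*
$$\int_0^\infty d^{\top}\nabla^2F(tx)\,d\;dt>0\quad\text{for some }x\in(0,\infty)^k,\ d\in\mathbb R^k.\tag{2}$$
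*There are $\epsilon,\gamma>0$ such that no efficient $(1-\epsilon)$-Bayesian incentive compatible mechanism for $\mathcal L(f)$ has ratio $(nm)^\gamma$, unless $NP=RP$.*

By (1), condition (2) holds for every valuation that is not entropy-concave. This gives part 2 of Theorems 1.1 and 1.2.

**Proof sketch** Consider a bidder whose value is proportional to $|S\cap A|^s$ for a random set $A$. We build a bid on a set $C$ of twice the size, in which $A$ is hidden as a large cut of a graph. Subsets of $A$ are worth a constant factor more than equally large subsets of $C$ from which no large cut can be read.

Suppose the mechanism almost never reveals a large cut. Truthfulness then implies that a bidder interested in $C$ does as well as a bidder interested in $A$ whose values are a constant factor higher. After $\log_2 n$ doublings, a bidder with polynomially small values for all the items does as well as one with large values for a few. This contradicts the welfare guarantee.

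Throughout this section, $n=2^\ell$ is large, $m=n^8$ and $m_0=m/n$. Implicit constants depend only on $f$.

### 2.1 The Bidding Language

Scale $f$ so that $f\le1$. Then $F$ is monotone and $|F(y)-F(y')|\le\min\{1,\|y-y'\|_1\}$. For $s\in(1/2,1)$, define
$$G(y)=\int_0^\infty F(ty)\,t^{-1-s}\,dt .$$
This function is monotone, satisfies $G(\lambda y)=\lambda^sG(y)$, and obeys $|G(y)-G(y')|=O(\|y-y'\|_1^s)$. It is positive on $(0,\infty)^k$, since $f\not\equiv0$.

**Lemma 2.2.** *There are rational $s,x,d$, with $x\pm d$ positive and $\|x\pm d\|_1\le1$, such that*
$$h(\beta)=\frac{G(x+\beta d)+G(x-\beta d)}{2G(x)}$$
*is convex on $[-1,1]$, with $h(0)=1$ and $h(\pm1)=1+\delta$ for some $\delta\in(0,1]$.*

*Proof.* Partial derivatives of $F$ are expectations of finite differences of $f$. A difference in coordinate $a$ vanishes when $n_a\ge q$. Hence the derivatives of $F$ at $tx$ decay exponentially in $t$, locally uniformly in $x>0$. We may therefore differentiate under the integral:
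$$d^\top\nabla^2G(x)\,d=\int_0^\infty t^{1-s}\,d^\top\nabla^2F(tx)\,d\;dt.$$
By (2) and dominated convergence, this is positive for a rational $s$ close to 1. By continuity we may take $x,d$ rational, and shrink $d$ until the second derivative is positive on the whole segment $x+[-1,1]d$ and this segment lies in $(0,\infty)^k$. Then $h$ is even and strictly convex. Rescaling $x$ and $d$ together gives the norm bound. Finally, $x\pm d\le2x$ gives $h\le2$. □

Fix these parameters and put $x^\pm=x\pm d$. For $z,z'\ge0$, let
$$g(z,z')=\frac{G(zx^++z'x^-)+G(zx^-+z'x^+)}{2G(x)}=(z+z')^s\,h\!\left(\frac{z-z'}{z+z'}\right),$$
with $g(0,0)=0$. The function $g$ is symmetric, monotone, homogeneous of degree $s$, and Hölder continuous with exponent $s$. It satisfies $g(z/2,z/2)=z^s$ and $g(z,z')\le2(z+z')^s$.

An *ideal valuation* is a nonnegative rational combination, of total weight at most 1, of polynomially many functions $S\mapsto g(z(S),z'(S))$. Here $z,z'$ are additive, with nonnegative rational coefficients satisfying $z(\{j\})+z'(\{j\})\le n^{-6}$ for each item $j$. From now on we measure all values and payments in units of the constant $G(x)$.

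**Lemma 2.3.** *Given an ideal valuation $v$, one can sample in polynomial time a bid $\tilde v\in\mathcal L(f)$ with $\mathbf E\max_S|\tilde v(S)-v(S)|=O(1/n)$.*

*Proof.* By the choice of units, it suffices to approximate a function $G(y(S))$, where $y(S)=\sum_{j\in S}y_j$, $y_j\in\mathbb Q_+^k$ and $\|y_j\|_1\le n^{-6}$. Note that $\|y(S)\|_1\le n^2$.

Let $t_0=n^{-\lceil3/(1-s)\rceil}$. Restricting the integral defining $G$ to $[t_0,n^2]$ loses at most
$$\frac{n^2t_0^{1-s}}{1-s}+\frac{n^{-2s}}{s}=O(1/n).$$

For $t$ in this interval, form a random term by placing each item $j$ independently on list $a$ with probability $ty_{j,a}$, and on no list with the remaining probability. Let $F_t(S)$ be its expected value on $S$. The contribution of item $j$ to the counts is within total variation distance $(t\|y_j\|_1)^2$ of a Poisson vector with mean $ty_j$. Hence
$$|F_t(S)-F(ty(S))|\le mt^2n^{-12}=t^2n^{-4}.$$
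Integrated against $t^{-1-s}$ up to $n^2$, this error is $O(n^{-2s})=O(1/n)$.

The function $F_t(S)\,t^{-1-s}$ is polynomially Lipschitz on $[t_0,n^2]$. So its integral is within $O(1/n)$ of a Riemann sum with polynomially many points and rational weights, of polynomial total weight. At each point, replace $F_t$ by the average of $K$ independent random terms. By Hoeffding's inequality and a union bound over the $2^m$ sets, the expected maximum error of this average is $O(\sqrt{m/K})$. A polynomially large $K$ suffices. □

### 2.2 Encoding Max-Cut

There are rational constants $0<\theta_0<\theta_1<1$ for which the following problem is NP-hard [15]. Given a multigraph $(V,E)$, distinguish the case that some cut contains at least a $\theta_1$ fraction of the edges from the case that every cut contains at most a $\theta_0$ fraction.

Assume there are no isolated vertices, and let $\pi_u=\deg(u)/(2|E|)$. We write $\mathbf E_u$ for expectation over $u\sim\pi$, and $\mathbf E_{uw}$ for expectation over a uniformly random edge. For a nonnegative vector $z=(z_{u+},z_{u-})_{u\in V}$, put
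$$z_u=z_{u+}+z_{u-},\qquad \bar z=\mathbf E_uz_u,\qquad \beta_u=\frac{z_{u+}-z_{u-}}{z_u},$$
with $\beta_u=0$ if $z_u=0$. Let $\operatorname{cut}(z)=\mathbf E_{uw}(1-\beta_u\beta_w)/2$. This is the expected fraction of edges cut by independent signs with means $\beta_u$. In particular, $\operatorname{cut}(z)>\theta_0$ certifies that the graph is a yes-instance.

For a small rational constant $\eta>0$, define
$$\Psi(z)=(1-\eta)\,\mathbf E_u z_u^s+\eta\,\mathbf E_{uw}\,g\!\left(\frac{z_{u+}+z_{w-}}2,\frac{z_{u-}+z_{w+}}2\right).$$
This function is monotone and homogeneous of degree $s$. By Jensen's inequality, $\Psi(z)\le2\bar z^s$.

**Lemma 2.4.** *For a suitable $\eta$ there are constants $1\le\kappa_0<\kappa_1\le2$ with the following properties.*

1. *If $\sigma:V\to\{+,-\}$ cuts at least a $\theta_1$ fraction of the edges, and $\mathbf 1_\sigma$ is the indicator vector of the pairs $(u,\sigma(u))$, then $\Psi(\mathbf 1_\sigma)\ge\kappa_1$.*
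2. *If $\operatorname{cut}(z)\le\theta_0$, then $\Psi(z)\le\kappa_0\bar z^s$.*

*Proof.* Let $\kappa_1=1+\eta\delta\theta_1$ and $\kappa_0=1+\eta\delta(\theta_0+\theta_1)/2$. At $\mathbf 1_\sigma$, the value of $g$ is $1+\delta$ on a cut edge and 1 on an uncut edge. This proves part 1.

For part 2 we may assume $\bar z=1$. Replacing each pair $(z_{u+},z_{u-})$ by $(\frac{1+\beta_u}2,\frac{1-\beta_u}2)$ moves it by $|z_u-1|$ in $\ell_1$. By Hölder continuity, the value of $g$ on the edge $uw$ is therefore at most
$$h\!\left(\frac{\beta_u-\beta_w}2\right)+C\left(|z_u-1|^s+|z_w-1|^s\right)$$
for a constant $C$. Apply Jensen's inequality to independent signs with means $\beta_u,\beta_w$. It bounds the first summand by $1+\delta(1-\beta_u\beta_w)/2$.

The function $\psi(t)=1+s(t-1)-t^s$ is nonnegative on $[0,\infty)$, vanishes only at 1, and grows linearly. So there is a constant $K$ such that
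$$2C|t-1|^s\le\delta(\theta_1-\theta_0)/2+K\psi(t)\qquad\text{for all }t\ge0.$$
Put $\bar\psi=\mathbf E_u\psi(z_u)=1-\mathbf E_uz_u^s$. Then
$$\Psi(z)\le(1-\eta)(1-\bar\psi)+\eta\left(1+\delta\theta_0+\frac{\delta(\theta_1-\theta_0)}2+K\bar\psi\right).$$
The right side is at most $\kappa_0$ if $\eta\le1/(K+1)$. □

Fix a rational $\rho\in(1,\sqrt2]$ and $\epsilon\in(0,1/2]$ such that $(1-\epsilon)\kappa_1\ge\rho\kappa_0$. Let $\gamma=(\log_2\rho)/10$ and $\omega=20\rho^{-\ell}$. For large $n$,
$$20/\sqrt n\le\omega\le1\qquad\text{and}\qquad(nm)^\gamma\le1/(25\omega).$$

### 2.3 The Basic Instance and the Prior

Choose $n\ge2|E|$, polynomial in the size of the graph. For $0\le j\le\ell$, a *level-$j$ set* contains each item independently with probability $2^j/n$. The level-$\ell$ set is $M$. For $A\subseteq M$, let
$$r_A(S)=(|S\cap A|/m_0)^s.$$

We use two kinds of random valuations.

- A *basic valuation* is $(r_A+\omega r_M)/10$, where $A$ is a level-0 set.
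- A *level-$j$ test valuation*, for $0\le j<\ell$, is built on a level-$(j+1)$ set $C$. Each item of $C$ independently receives a label $(u,b)$, where $u\sim\pi$ and $b$ is an independent uniform sign. Let $z(S)_{ub}$ be the number of items of $S\cap C$ labeled $(u,b)$, divided by $\pi_um_0$. The valuation is $\rho^{-j-1}\Psi(z(S))$.

Both kinds are ideal, because $1/(\pi_um_0)\le n^{-6}$. In a test valuation, $\overline{z(S)}^{\,s}=r_C(S)$, so all values are at most $2n$. We call $S$ *revealing* for a test valuation if $\operatorname{cut}(z(S))>\theta_0$.

The prior is sampled as follows. With probability $1-n^{-2}$, draw a basic valuation. Otherwise draw a test valuation at a uniformly random level. Then convert it to a bid by Lemma 2.3. This bid is the bidder's true valuation.

Suppose a mechanism is $(1-\epsilon)$-Bayesian incentive compatible and has ratio $(nm)^\gamma$ on this prior. Conditioned on bidder $i$ being basic, with level-0 set $A_i$, put
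$$X_i=\mathbf E\,r_{A_i}(S_i),\qquad Y_i=\mathbf E\,r_M(S_i).$$

**Lemma 2.5.** *Some bidder $i$ satisfies $X_i\ge\omega(1+Y_i)/2$.*

*Proof.* Give each basic bidder the items that belong to her level-0 set and to no other bidder's. For each item this happens independently with probability at least $1/(en)$. So with probability $1-o(1)$, a given bidder is basic and receives at least $m_0/4$ items, of ideal value at least $1/40$. The errors of Lemma 2.3 total $O(1)$ in expectation. Hence the expected optimum is at least $n/50$, and the mechanism's expected welfare is at least $\omega n/2$.

Test bidders contribute $O(1)$ in expectation. Therefore
$$\frac1{10}\sum_i(X_i+\omega Y_i)\ge\frac{\omega n}2-O(1).$$
By concavity, every allocation has $\sum_ir_M(S_i)\le n$, so $\sum_iY_i\le2n$. It follows that
$$\sum_iX_i\ge3\omega n-O(1)\ge2\omega n\ge\sum_i\omega(1+Y_i)/2.\qquad\square$$

### 2.4 The Reduction

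Fix the bidder given by Lemma 2.5 and drop her index. Each report $v'$ in the support gives her a random bundle $S_{v'}$ and an expected payment $p(v')\ge0$. The randomness includes the other bidders' valuations. For an arbitrary set function $v$, define
$$U(v)=\max\Big\{0,\ \max_{v'}\big(\mathbf E\,v(S_{v'})-p(v')\big)\Big\}.$$
The function $U$ is monotone and 1-Lipschitz in the supremum norm. Since payments are nonnegative, $U(\lambda v)\le\lambda U(v)$ for $0\le\lambda\le1$.

For $v$ in the support, let $\hat U(v)=\mathbf E\,v(S_v)-p(v)$ be the truthful utility. The incentive inequality with $v'=v$ gives $\hat U(v)\ge0$. Together with the other incentive inequalities, this yields
$$\hat U(v)\ge(1-\epsilon)U(v).\tag{3}$$

Let $U_j=\mathbf E\,U(\kappa_0\rho^{-j}r_A)$, where $A$ is a level-$j$ set. Let $q_j$ be the probability that the bidder receives a revealing bundle, conditioned on her being a level-$j$ test bidder.

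**Lemma 2.6.** *If the graph is a yes-instance and $q_j\le n^{-2}$, then $U_{j+1}\ge U_j-O(1/n)$.*

*Proof.* Put $\lambda=\rho^{-j-1}$. Let $v$ be a random level-$j$ test valuation, built on $C$, and let $\tilde v$ be its bid. We bound $\mathbf E\,\hat U(\tilde v)$ from both sides.

By Lemma 2.4(2), a bundle that is not revealing has $v(S)\le\lambda\kappa_0r_C(S)$. Every bundle has $v(S)\le2n$. Hence
$$\mathbf E\,\hat U(\tilde v)\le\mathbf E\,U(\lambda\kappa_0r_C)+2nq_j+O(1/n)\le U_{j+1}+O(1/n).$$

For the lower bound, fix a cut $\sigma$ with value at least $\theta_1$. Let $A$ be the set of items whose label has the form $(u,\sigma(u))$. Then $A$ is a level-$j$ set. Conditioned on $A$, the vertices labeling its items are independent with distribution $\pi$.

Fix $A$ and any set $S$. The coordinate $(u,\sigma(u))$ of $z(S\cap A)$ has mean $|S\cap A|/m_0$ and variance at most $m/(\pi_um_0^2)\le n^{-5}$. Its other coordinates are zero. Monotonicity, Hölder continuity and Lemma 2.4(1) give
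$$\mathbf E[\Psi(z(S))\mid A]\ \ge\ \Psi\!\left(\frac{|S\cap A|}{m_0}\mathbf 1_\sigma\right)-O(n^{-5s/2})\ \ge\ \kappa_1r_A(S)-O(1/n).$$

The report attaining $U(\lambda\kappa_1r_A)$, if this quantity is positive, can be chosen as a function of $A$ alone. Applying the last inequality to its random bundle shows that
$$\mathbf E\,U(v)\ge\mathbf E\,U(\lambda\kappa_1r_A)-O(1/n).$$
By (3), Lemma 2.3, and the properties of $U$,
$$\mathbf E\,\hat U(\tilde v)\ge\mathbf E\,U\big((1-\epsilon)\lambda\kappa_1r_A\big)-O(1/n)\ge U_j-O(1/n).$$
The last step uses $(1-\epsilon)\kappa_1\ge\rho\kappa_0$. □

*Proof of Theorem 2.1.* We first show that in a yes-instance some $q_j$ exceeds $n^{-2}$. Suppose not. Then $U_\ell\ge U_0-O(\ell/n)$ by Lemma 2.6.

Let $P\ge0$ and $H\ge0$ be the bidder's expected payment and expected truthful utility, conditioned on her being basic. Lemma 2.5 gives $\omega Y\le2X$, so
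$$H\le(X+\omega Y)/10-P+O(1/n)\le0.3X-P+O(1/n).$$
Thus both $H$ and $P$ are at most $0.3X+O(1/n)$.

In the definition of $U_0$ we may use a basic bid built from the same set $A$. Since $\kappa_0\ge1$, this gives
$$U_0\ge X-P\ge0.7X-O(1/n).$$
On the other hand, every basic valuation is pointwise at least $\omega r_M/10\ge\kappa_0\rho^{-\ell}r_M$. By (3),
$$H\ge U_\ell/2-O(1/n)\ge0.35X-O(\ell/n).$$
Comparing the two bounds on $H$ gives $X=O(\ell/n)$. This contradicts $X\ge\omega/2\ge10/\sqrt n$.

We can now decide the Max-Cut problem. Draw $n$ bids from the prior, keeping the labels used to build them, and run the mechanism. Accept if some test bidder receives a revealing bundle. This check uses only rational arithmetic, and it never accepts a no-instance. It accepts a yes-instance with probability at least $1/(\ell n^4)$.

By Markov's inequality, stopping the mechanism after a suitable polynomial number of steps loses at most half of this probability. The rational probabilities in the sampler can be simulated with exponentially small error. Polynomially many repetitions give an $RP$ algorithm. □

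## 3 A Truthful-in-Expectation Mechanism for Entropy-Concave Valuations

Let $L=\lceil30\log_2(nm)\rceil$. For a set $O$, let $O(p)$ be a random subset that keeps each element independently with probability $p$. The *multilinear extension* of $v$ at $y\in[0,1]^M$ is the expected value of a set containing each item $j$ independently with probability $y_j$.

**Theorem 3.1.** *Suppose the valuations are entropy-concave and their multilinear extensions can be evaluated in polynomial time. There is an efficient truthful-in-expectation mechanism whose expected welfare is at least*
$$\frac12\sum_i\mathbf E\,v_i\big(O_i(\tfrac1{3L})\big)$$
*for every allocation $(O_1,\dots,O_n)$.*

For subadditive $v$, a random partition of $O$ into $3L$ parts shows that $\mathbf E\,v(O(\frac1{3L}))\ge v(O)/(3L)$. The ratio is then at most $6L$. For a term with $k$ roles, the value of $O$ is already attained by at most $k$ of its items, so the ratio for sums of such terms is at most $2(3L)^k$.

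The multilinear extension of a term is
$$\sum_Wc_W\Big(1-\prod_{a\in W}\prod_{j\in A_a}(1-y_j)\Big),$$
which is easy to evaluate for a fixed type. Theorem 3.1 and Lemma 3.2 below therefore give Theorem 1.2(1) and the exact statement in Theorem 1.1(1). Appendix A treats value queries.

**Proof sketch** We associate a lottery over bundles with each fractional bundle, in such a way that a bidder's expected value is concave in the fractional bundle. We then show that the lotteries of all bidders can be run together without conflicts. The mechanism maximizes total expected value and charges VCG payments.

### 3.1 The Lotteries

**Lemma 3.2.** *Terms of an entropy-concave type are entropy-concave, as are nonnegative combinations of entropy-concave functions. If $v$ is entropy-concave with Poisson extension $V$, then for every positive $x$,*
$$\int_1^\infty\nabla^2V(tx)\,dt\preceq0.$$

*Proof.* The form $Q_f$ is linear in $f$. For a term $v$ with lists $A_a$, we have $Q_v(x,d)=Q_f(x',d')$, where $x'_a=x(A_a)$ and $d'_a=d(A_a)$. If $A_a$ is empty, this holds with $d'_a=0$ in the limit $x'_a\downarrow0$. This proves the first claim.

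For the second, let $R$ contain each item $j$ independently with probability $1-e^{-x_j}$. Then $\Pr[R\cap W=\emptyset]=e^{-x(W)}$, so
$$\sum_Wc_We^{-x(W)}\frac{d(W)^2}{x(W)}=\mathbf E_R\sum_{W:\,W\cap R=\emptyset}c_W\frac{d(W)^2}{x(W)}=\mathbf E_R\lim_{\lambda\to\infty}Q_v(x+\lambda\mathbf 1_R,d)\ge0.$$
Now apply (1) with $t_0=1$. □

Let $T=C(nm)^3$, where $C$ is a large integer constant. For $\xi\in(0,1)$, define
$$\tau(\xi)=\min\{T,\lfloor T/\xi\rfloor/T\}.$$
Then $1\le\tau(\xi)\le1/\xi$. For uniform $\xi$, the variable $1/\xi$ has density $t^{-2}$ on $[1,\infty)$. Its rounded version $\tau(\xi)$ takes polynomially many values, with explicit rational probabilities.

For $x\in[\frac1{2n},1]^M$, the lottery $\Lambda(x)$ is as follows.

- With probability $1/2$, draw $\xi$ uniformly. Then include each item $j$ independently with probability $(1-e^{-\tau(\xi)x_j})/L$.
- With probability $(1-\|x\|_2^2/m)/(2n)$, output $M$.
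- Otherwise output $\emptyset$.

The second branch supplies strong concavity. A similar perturbation is used in [11].

**Lemma 3.3.** *If $v$ is entropy-concave, then $w(x)=\mathbf E_{S\sim\Lambda(x)}v(S)$ satisfies $\nabla^2w(x)\preceq-\frac{v(M)}{2nm}I$.*

*Proof.* The function $S\mapsto\mathbf E\,v(S(1/L))$ is an average of terms of type $v$ with lists of size at most one. So it is entropy-concave. Let $V$ be its Poisson extension, and put $\varphi(t)=t^2\nabla^2V(tx)$. Then
$$\nabla^2w(x)=\tfrac12\,\mathbf E\,\varphi(\tau(\xi))-\frac{v(M)}{nm}I.$$
Lemma 3.2 gives $\mathbf E\,\varphi(1/\xi)\preceq0$. It remains to bound the effect of rounding $1/\xi$.

Differentiating $V(y)$ one or more times in coordinate $j$ replaces the two weights $1-e^{-y_j}$ and $e^{-y_j}$ by weights of absolute value $e^{-y_j}$. So every partial derivative of order 2 or 3 at $tx$ has absolute value at most $8v(M)e^{-t/(2n)}$. Hence the entries of $\varphi$ are $O(n^2)v(M)$, and those of $\varphi'$ are $O(mn^2)v(M)$.

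Except with probability $1/T$, we have $|\tau(\xi)-1/\xi|\le1/T$. Thus $\mathbf E\varphi(\tau(\xi))-\mathbf E\varphi(1/\xi)$ has operator norm $O(m^2n^2/T)\,v(M)$. For large $C$, this is at most $v(M)/(nm)$. □

### 3.2 Running the Lotteries Together

Let
$$\mathcal P=\Big\{x\in\mathbb R^{n\times m}:\ x_{ij}\ge\tfrac1{2n}\text{ for all }i,j,\ \ \sum_ix_{ij}\le1\text{ for all }j\Big\}.$$

**Lemma 3.4.** *Given $x\in\mathcal P$, one can efficiently sample disjoint bundles $S_1,\dots,S_n$ such that each $S_i$ has distribution exactly $\Lambda(x_i)$. It suffices that $x$ can be computed to $b$ bits in time polynomial in $b$ and the input size.*

*Proof.* With probability $1/2$, choose a uniformly random bidder $i$ and give her $M$ with probability $1-\|x_i\|_2^2/m$. This implements the second branch. With the remaining probability we implement the first branch, as follows.

Compute rationals $\bar x_{ij}\in[x_{ij},x_{ij}+1/n]$. For $r\in\mathbb Z_n$, represented by $0,\dots,n-1$, let
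$$y_{ij}(0)=1,\qquad y_{ij}(r)=\min\{1,n\bar x_{ij}/r\}\quad(r\ne0).$$
We first find shifts $u_1,\dots,u_n\in\mathbb Z_n$ such that
$$\sum_iy_{ij}(r+u_i)\le L\qquad\text{for all }r\in\mathbb Z_n,\ j\in M.\tag{4}$$

For independent uniform shifts, the left side is a sum of independent variables in $[0,1]$. Its mean is at most
$$1+(1+\ln n)\sum_i\bar x_{ij}\le3+2\ln n\le L/6.$$
By the Chernoff bound, it exceeds $L$ with probability at most $2^{-L}$. So (4) holds with probability at least $1-nm2^{-L}\ge1/2$. We resample until it does.

Now draw a fresh uniform $\theta\in[0,1)$, and let $\xi_i$ be the fractional part of $\theta+u_i/n$. Each $\xi_i$ is exactly uniform, whichever shifts were chosen. With $r=\lfloor n\theta\rfloor$, we have
$$1-e^{-\tau(\xi_i)x_{ij}}\le\min\{1,x_{ij}/\xi_i\}\le y_{ij}(r+u_i).$$
By (4), for each item $j$ the numbers $(1-e^{-\tau(\xi_i)x_{ij}})/L$ sum to at most 1 over the bidders. Assign the items independently according to these probabilities.

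Each random decision compares a uniform real with polynomially many thresholds that can be computed to any precision. Generate the bits of the uniform real, and refine the thresholds, until the comparison is decided. The probability that $b$ bits do not suffice is at most $\mathrm{poly}(n,m)\,2^{-b}$. The sampling is therefore exact and efficient. □

### 3.3 The Mechanism

*Proof of Theorem 3.1.* Let $w_i(x_i)$ be the expected reported value of bidder $i$ for $\Lambda(x_i)$. Let $x^*$ maximize $\sum_iw_i(x_i)$ over $\mathcal P$. If $v_i(M)=0$, fix $x^*_{ij}=1/(2n)$ for all $j$, which does not change the maximum. Allocate by Lemma 3.4, and charge bidder $i$ an expected amount
$$p_i=\max_{x\in\mathcal P}\sum_{i'\ne i}w_{i'}(x_{i'})-\sum_{i'\ne i}w_{i'}(x^*_{i'}).$$

*Truthfulness.* The distribution of bidder $i$'s bundle depends only on $x^*_i$. Her expected utility is therefore the objective at $x^*$, evaluated with her true valuation and the others' reports, minus a quantity she cannot affect. The true report maximizes this. Also $0\le p_i\le w_i(x_i^*)$.

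*Efficiency.* Each $w_i$ is a quadratic function plus a polynomial-size combination of evaluations of the multilinear extension. So values and gradients can be computed to $b$ bits in polynomial time. The ellipsoid method [14] maximizes a concave function with these properties over $\mathcal P$, to additive error $2^{-b}$, in polynomial time.

By Lemma 3.3, the objective is strongly concave in the free variables, and the modulus has polynomial bit length. Hence $x^*$ itself can be computed to any precision, as Lemma 3.4 requires. The same is true of $p_i$. To charge it exactly in expectation, charge $v_i(M)$ with probability $p_i/v_i(M)$, or nothing if $v_i(M)=0$.

*Welfare.* The point $x_{ij}=\frac1{2n}+\frac12\mathbf 1[j\in O_i]$ lies in $\mathcal P$. Condition on the first branch of $\Lambda(x_i)$ and on $\xi$. Each item of $O_i$ is then included independently with probability at least $(1-e^{-1/2})/L\ge1/(3L)$. The bound follows from monotonicity. □

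## 4 Classifying Specific Bidding Languages

We call a language *polynomially hard* if the conclusion of Theorem 2.1 holds for it.

### 4.1 Budgets

**Corollary 4.1.** *Weighted sums of the functions $\min\{2,|S\cap A|+2|S\cap B|\}$, with $A\cap B=\emptyset$, are polynomially hard.*

*Proof.* For the counting type $\min\{2,n_1+2n_2\}$, we have $F(y)=2-(2+y_1)e^{-y_1-y_2}$. Take $x=(\frac12,\frac12)$ and $d=(2,-1)$. Then $d^\top\nabla^2F(tx)\,d=(2-t/2)e^{-t}$, whose integral is $3/2>0$. □

The next example adapts the budget-additive counterexample of [11]. It exhibits a sharp threshold. It also shows that, even for submodular functions, entropy-concavity is weaker than concavity of the Poisson extension.

**Proposition 4.2.** *Take roles $a_1,a_2,a_3,b_1,b_2$, identified with their indicator variables. For $\mu>0$, let*
$$f_\mu=\min\{2,\ a_1+a_2+a_3+2b_1+2b_2\}+\mu(b_1+b_2).$$
*Then $f_\mu$ is entropy-concave if and only if $\mu\ge1$. Its Poisson extension is not concave for any $\mu<2$.*

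*Proof.* Let $N$ be the set of all five roles, and let $W_i=N\setminus\{a_i\}$. The nonzero coefficients are $c_{W_i}=1$, $c_{\{b_j\}}=\mu$ and $c_N=-1$. The five linear forms $d(W_i)$ and $d_{b_j}$ are independent, and
$$2d(N)=\sum_id(W_i)-\sum_jd_{b_j}.$$
By the Cauchy–Schwarz inequality and its equality case, $Q_{f_\mu}(x,\cdot)\ge0$ exactly when
$$\sum_ix(W_i)+\frac{x_{b_1}+x_{b_2}}\mu\le4x(N).$$
The left side equals $2x(N)+(1+1/\mu)(x_{b_1}+x_{b_2})$. So the inequality holds for all positive $x$ exactly when $\mu\ge1$. The same calculation shows that $-d^\top\nabla^2F(0)\,d=\sum_Wc_Wd(W)^2$ is nonnegative for all $d$ exactly when $3+2/\mu\le4$. □

### 4.2 Coverage

**Corollary 4.3.** *Let $\Gamma$ be finite, and allow the lists of a term to overlap. If every $f\in\Gamma$ is a coverage function, there is an efficient truthful-in-expectation mechanism with ratio $e/(e-1)$. Otherwise the language is polynomially hard.*

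*Proof.* In the first case every bid is an explicit coverage valuation, and the mechanism of [11] applies.

Otherwise some $f\in\Gamma$ has a coefficient $c_{W_0}<0$. Define a type $f'$ whose roles are the nonempty subsets of $[k]$, by $f'(\mathcal T)=f(\bigcup_{T\in\mathcal T}T)$. Every term of type $f'$ is a term of type $f$ with overlapping lists.

The expansion of $f'$ has coefficient $c_W$ on the set $W'=\{T:T\cap W\ne\emptyset\}$. The indicator vectors of the sets $W'$ are linearly independent, by uniqueness of the expansion of Section 1. Choose $d$ with $d(W_0')=1$ and $d(W')=0$ for all $W\neq W_0$. Then $Q_{f'}(x,d)=c_{W_0}/x(W_0')<0$. □

**Corollary 4.4.** *For every $\mu>0$, there is a polynomially hard submodular language whose bids are all within a factor $1+\mu$ of coverage bids.*

*Proof.* We may take $\mu$ rational. Let $f\le1$ be a submodular type on $[k]$ with $Q_f(x,d)<0$, such as a multiple of $f_{1/2}$. On $k+1$ roles, define $f'(T)=\mathbf 1[T\ne\emptyset]+\mu f(T\cap[k])$. Extend $x$ by any positive coordinate, and extend $d$ by $d_{k+1}=-d([k])$. At these vectors, $Q_{f'}=\mu Q_f(x,d)<0$. □

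### 4.3 Substitutes and Complements

**Proposition 4.5.** *Gross substitutes valuations and supermodular valuations are entropy-concave.*

*Proof.* For gross substitutes, the Poisson extension is concave [11], and (1) gives the claim. We recall why. Write $f_R(T)=f(R\cup T)-f(R)$. The matrix $-\nabla^2F(x)$ is an average of the matrices
$$B_{ab}=f_R(\{a\})+f_R(\{b\})-f_R(\{a,b\}).$$
Submodularity and monotonicity give $0\le B_{ab}\le B_{aa}$. The local characterization of gross substitutes [17] gives $B_{ab}\ge\min\{B_{ac},B_{bc}\}$ for distinct $a,b,c$. So for each $\theta>0$, the matrix $\mathbf 1[B_{ab}\ge\theta]$ consists of disjoint all-ones diagonal blocks and zeros. Integrating over $\theta$ shows that $B\succeq0$.

Now let $f$ be supermodular. Its additive part $T\mapsto\sum_{a\in T}f(\{a\})$ is a coverage function. After subtracting it, we may assume that $f$ vanishes on singletons. Then $F(tx)=O(t^2)$ as $t\to0$, so
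$$\Phi(x)=\int_0^\infty F(tx)\,t^{-2}\,dt$$
is finite. By (1), $d^\top\nabla^2\Phi(x)\,d=-Q_f(x,d)$. Let $E_1,\dots,E_k$ be independent standard exponential variables. Substituting $\theta=1/t$ gives
$$\Phi(x)=\mathbf E\int_0^\infty f(\{a:x_a/E_a\ge\theta\})\,d\theta .$$
The inner integral is the Lovász extension of $f$ at $(x_a/E_a)_a$. This extension is concave for supermodular $f$ [16], so $\Phi$ is concave. □

We can now prove the first assertion of Theorem 1.2. Replace each $f\in\Gamma$ by
$$f^\sharp(T)=|\{R\subseteq T:f(R)>0\}|.$$
This is a sum of conjunctions, so it is supermodular. It vanishes on the same sets as $f$, so the two agree up to constant factors. Running the allocation rule of Theorem 3.1 on the modified bids gives ratio $O(\log^k nm)$ for the original ones. Thus the polynomial hardness in Theorem 1.2 is always caused by the incentive constraints.

## A Appendix for Section 3

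We complete the proof of Theorem 1.1(1) by implementing the mechanism with value queries. Dughmi, Roughgarden, Vondrák and Yan [10] did this for the mechanism of [11], also at the price of approximate truthfulness.

Fix $\epsilon\in(0,1)$. Put $B_i=v_i(M)$, $B=\max_iB_i$ and $B_{-i}=\max_{i'\ne i}B_{i'}$. Let
$$K=\frac{2n}\epsilon,\qquad\eta=\frac1{24LnK},\qquad\zeta=\frac{\eta\epsilon}{8n},\qquad\phi_i=\eta B_{-i}.$$
Let $W^*$ and $W^*_{-i}$ be the maxima over $\mathcal P$ of $\sum_{i'}w_{i'}$ and $\sum_{i'\ne i}w_{i'}$, respectively.

Value queries give unbiased estimators of $w_i$ and its gradient, bounded by $\mathrm{poly}(n,m)B_i$. Projected stochastic gradient ascent and averaging therefore compute the following efficiently.

- A point $\hat x\in\mathcal P$ with $\mathbf E[W^*-\sum_iw_i(\hat x_i)]\le\zeta B$.
- Given $\hat x$, an estimate $\hat w_i$ of $w_i(\hat x_i)$ with expected absolute error at most $\zeta B_i$.
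- Given $\hat x$, an estimate $q_i\ge0$ of $W^*_{-i}-\sum_{i'\ne i}w_{i'}(\hat x_{i'})$ with expected absolute error at most $\zeta B_{-i}$. This estimate queries only the other bidders.

With probability $1/2$, the mechanism gives $M$ for free to a uniformly random bidder. Otherwise it computes the quantities above and samples bundles for $\hat x$ by Lemma 3.4. It *serves* bidder $i$ if $B_i>\phi_i$ and at least one of $B_i\ge K\phi_i$ and $\hat w_i\ge q_i+\phi_i$ holds. A served bidder receives her bundle and pays $q_i+\phi_i$. The others receive and pay nothing.

*Welfare.* Every unserved bidder has $B_i\le K\eta B$. Also $B\le\mathrm{OPT}$ and $W^*\ge\mathrm{OPT}/(6L)$. The second branch therefore has expected welfare at least
$$W^*-\zeta B-nK\eta B\ge\mathrm{OPT}/(12L),$$
and the ratio is at most $24L$.

*Incentives.* Fix bidder $i$ and the other reports. Define $B_i$, $B$, $w_i$ and $W^*$ using her true valuation. The first branch gives her $B_i/n$ regardless of her report.

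If $B_i\le\phi_i$, no report earns positive utility in the second branch, and the true report earns zero. So assume $B_i>\phi_i$, which implies $B\le B_i/\eta$. Put $D=W^*-W^*_{-i}\ge0$ and $Z=w_i(\hat x_i)-q_i-\phi_i$.

Under any report, $Z$ is at most $D-\phi_i$ plus the absolute error of $q_i$. Her utility in the second branch is therefore at most $(D-\phi_i)_++\zeta B$.

Under the true report, $\mathbf E|Z-(D-\phi_i)|\le2\zeta B$. There are two cases.

- If $B_i\ge K\phi_i$, she is always served. She earns $\mathbf EZ\ge(D-\phi_i)_+-B_i/K-2\zeta B$.
- Otherwise she is served exactly when $Z+\hat w_i-w_i(\hat x_i)\ge0$. She earns at least $\mathbf EZ_+-\zeta B_i\ge(D-\phi_i)_+-3\zeta B$.

In both cases the true report falls short of the upper bound by at most $B_i/K+4\zeta B\le\epsilon B_i/n$. This is an $\epsilon$ fraction of her utility in the first branch. The mechanism is therefore $(1-\epsilon)$-truthful in expectation. □
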